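\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Nil}{\mathrm{Nil}}

\newtheorem{theorem}{{\bf Theorem}}
\newtheorem{corollary}{{\bf Corollary}}
\newtheorem{proposition}{{\bf Proposition}}
\newtheorem{lemma}{{\bf Lemma}}
\newtheorem{remark}{Remark}

\begin{document}

\title[A universal model for the Euler equations]
{A universal model in dimension four for the dynamics of the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit real analytic metric on a closed $4$-manifold whose incompressible Euler equations are universal. Every symplectic embedding of a ball, of any dimension, is a $C^\infty$ limit of return maps on finite-dimensional invariant manifolds of global smooth solutions. Every hyperbolic set of a diffeomorphism of a closed manifold is realized up to topological conjugacy. In the universality theorems of Tao and Torres de Lizaur the manifold depends on the dynamics to be realized.
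\end{abstract}
\maketitle

\section{Introduction and statement of results}

An ideal fluid on a closed oriented Riemannian manifold $(M,g)$ is described by a time-dependent divergence-free vector field $u$ which solves the {\it Euler equations} $\partial_tu+\nabla_uu=-\mathrm{grad}\,p$. In terms of the 1-form $v=g(u,\cdot)$ they read
\begin{equation}\label{eq:euler}
\partial_tv+i_u\,dv=-dB,
\end{equation}
where $B=p+\frac12|u|^2$ is an unknown function. A vector field $X$ on a finite-dimensional manifold $N$ {\it embeds} in the Euler equations of $(M,g)$ if there is a smooth embedding of $N$ in the space of smooth divergence-free vector fields on $M$ which sends integral curves of $X$ to solutions of (\ref{eq:euler}).

Tao \cite{Ta17,Ta18} raised the question of whether the Euler equations are {\it universal}, that is, whether essentially every finite-dimensional dynamical system can be found inside them. He proved that any quadratic ODE on $\R^n$ which preserves an inner product embeds in the Euler equations of a suitable metric on $SO(n)\times\T^{n+1}$ \cite{Ta18}. He also showed that the incompressible flows in some open set of flows on a torus can be approximated by projections of Euler flows on warped products \cite{Ta20}. The strongest result known to us is due to Torres de Lizaur \cite{To22}: any flow on a closed manifold embeds, after an arbitrarily small perturbation, in the Euler equations of some $(M,g)$. Building on it, Cardona, Miranda and Peralta-Salas embedded a flow which simulates a universal Turing machine, with $M$ of very large dimension \cite{CMP}.

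In all these theorems the Riemannian manifold is built from the system that one wants to realize. Its dimension grows with the dimension of the system and, when there is an approximation, with the accuracy. They therefore leave open whether the Euler equations of {\it one} manifold can be universal. On fixed manifolds of low dimension much less is known. There are invariant tori of any dimension filled with quasi-periodic solutions \cite{CF,EPT}. There are also steady solutions with very complicated particle paths \cite{BFP,CMPP}, but each of those is a single fixed point of the evolution (\ref{eq:euler}).

The same distinction appears for geometric structures, where one looks for a single model from which all structures of a given type can be induced. Marrero, Mart{\'\i}nez Torres and Padr\'on \cite{MMP}, in the line of Narasimhan and Ramanan \cite{NR}, obtain such models for 1-forms and for locally conformal symplectic structures. Their method has two steps. The coefficients $f_i$ of a 1-form $\sum f_i\,dx_i$ are turned into coordinates of the model, so that the information is carried by the map and not by the target. This solves the problem up to an exact form, which is then corrected.

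We seek such a model for the Euler equations, and our construction resembles this scheme. The coefficients of an ODE, which in \cite{Ta18,To22} are stored in the metric, become fibre coordinates of $T^*M$. They are then carried by the 1-form $v$, that is, by the initial condition. We solve (\ref{eq:euler}) up to an exact form, and the pressure supplies the correction. The outcome is a single universal manifold, of dimension four.

Let $\Nil$ be the quotient of $\R^3$ by the group generated by $(x_1,x_2,x_3)\mapsto(x_1+1,x_2,x_3-x_2)$ and by the unit translations in $x_2$ and $x_3$. It carries the coframe
\[\alpha_1=dx_1,\qquad \alpha_2=dx_2,\qquad \alpha_3=dx_3+x_1dx_2,\qquad d\alpha_3=\alpha_1\wedge\alpha_2 .\]
Let $z$ be the coordinate on $S^1=\R/2\pi\Z$ and let $\varphi(z)=3/(5-4\cos z)$. From now on $M=S^1\times\Nil$ is the Kodaira--Thurston manifold, with the metric
\begin{equation}\label{eq:metric}
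g=\varphi\,dz^2+\tfrac12(\cos z\,\alpha_1+\sin z\,\alpha_2)^2+2(\cos z\,\alpha_2-\sin z\,\alpha_1)^2+\varphi^{-1}\alpha_3^2 .
\end{equation}

Suppose that $(N,X)$ embeds in the Euler equations of $(M,g)$. Let $\Sigma\subset N$ be a submanifold to which $X$ is nowhere tangent, identified by a chart with an open subset of $\R^{2n}$. If the first return map to $\Sigma$ is defined and smooth on an open set $U\subset\Sigma$, we call the resulting map $P\colon U\to\R^{2n}$ an {\it Euler return map}. We say that a map $F$, defined on an open set, is a {\it limit} of a class of maps if for every compact subset $K$ of its domain there is a sequence in the class, defined near $K$, which converges to $F$ uniformly on $K$ with all derivatives.

\begin{theorem}\label{thm:main}
For every $n\geq1$, every symplectic embedding of an open ball of $\R^{2n}$ into $\R^{2n}$ is a limit of Euler return maps of the $4$-manifold $(M,g)$.

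The embedded flows can be taken to be Hamiltonian flows on $T^*S^1\times\R^{2n}$ with compact energy levels. In particular they consist of smooth solutions which are defined for all time and bounded in every $C^m$ norm. The section $\Sigma$ lies in an energy level, and the return maps are symplectic.
\end{theorem}

This is universality in the sense used by Turaev \cite{Tu03} for symplectic maps, and it holds for all $n$ at once. Dynamics which are not conservative are reached through cotangent lifts.

\begin{corollary}\label{cor}
Let $f$ be a diffeomorphism of a closed manifold $Q$ of any dimension.
\begin{enumerate}
\item There are an embedding $j\colon Q\to\R^{2n}$ and Euler return maps $P_i$ of $(M,g)$ such that $P_i\circ j\to j\circ f$ in $C^\infty(Q,\R^{2n})$.
\item If $\Lambda\subset Q$ is a compact hyperbolic set of $f$, then some Euler return map of $(M,g)$ has a compact hyperbolic set on which it is topologically conjugate to $f|_\Lambda$.
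\end{enumerate}
\end{corollary}

Thus the Euler equations of $(M,g)$ contain a suspension of every horseshoe, of every hyperbolic attractor and of every Anosov diffeomorphism.

Theorem \ref{thm:main} rests on a family of exact solutions. Let $R_\theta$ be the rotation of $\R^2$ by the angle $\theta$, and let
\[G_\theta=R_\theta\begin{pmatrix}2&0\\0&1/2\end{pmatrix}R_{-\theta},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\]
We write points of $\R^{2n}$ as $\xi=(\xi_1,\dots,\xi_n)$ with $\xi_j=(q_j,p_j)\in\R^2$, and we let $R_\theta$ and $J$ act on each factor. The Hamiltonian vector field of a function $h$ on $\R^{2n}$ is $X_h=J\nabla h$. Given $\omega_1,\dots,\omega_n>0$, set
\[A_\theta(\xi)=\frac12\sum_{j=1}^n\omega_j\langle G_\theta\xi_j,\xi_j\rangle .\]

\begin{theorem}\label{thm:osc}
Let $n\geq1$ and $\varepsilon,\omega_1,\dots,\omega_n>0$. For all $V$ in a dense subset of $C^\infty(S^1)$, the system
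\begin{equation}\label{eq:system}
\dot\theta=b,\qquad \dot b=-V'(\theta)-\varepsilon\,\partial_\theta A_\theta(\xi),\qquad \dot\xi=X_{A_\theta}(\xi)
\end{equation}
on $S^1\times\R\times\R^{2n}$ embeds in the Euler equations of $(M,g)$.
\end{theorem}

System (\ref{eq:system}) describes a rotor coupled to $n$ linear oscillators. It is Hamiltonian for the form $d\theta\wedge db+\varepsilon\sum dq_j\wedge dp_j$ and the proper function
\[H=\tfrac12b^2+V(\theta)+\varepsilon A_\theta(\xi).\]
The potential $V$ will serve as a program, which the rotor runs through once in each turn.

In section \ref{sec:exact} we write the Euler equations of $(M,g)$ modulo exact forms, and in section \ref{sec:osc} we prove theorem \ref{thm:osc}. Section \ref{sec:return} shows how the choice of $V$ produces compositions of certain shears as limits of return maps. In section \ref{sec:shears} we prove that these compositions are dense, which gives theorem \ref{thm:main}. Corollary \ref{cor} is proved in section \ref{sec:hyp}. The last section lists what remains open.

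\section{The Euler equations modulo exact forms}\label{sec:exact}

In this section we reduce (\ref{eq:euler}) to a system in one space variable. Integrals over $S^1$ are taken with respect to the invariant measure of total mass 1, and a prime denotes a derivative on $S^1$. Note that
\begin{equation}\label{eq:poisson}
\varphi(z)=\sum_{k\in\Z}2^{-|k|}e^{ikz},
\end{equation}
so that $\int\varphi=1$.

Let $E_1=\partial_{x_1}$, $E_2=\partial_{x_2}-x_1\partial_{x_3}$, $E_3=\partial_{x_3}$ be the frame dual to $\alpha_1,\alpha_2,\alpha_3$. For $y\in\R^2$ we abbreviate $y\cdot\alpha=y_1\alpha_1+y_2\alpha_2$ and $y\cdot E=y_1E_1+y_2E_2$. In the frame $E_1,E_2$ the two middle terms of (\ref{eq:metric}) have matrix $G_z^{-1}$, which has determinant 1. Hence the volume form of $g$ is $dz\wedge\alpha_1\wedge\alpha_2\wedge\alpha_3$.

Given smooth functions $b(t)\in\R$, $y(t,z)\in\R^2$ and $\eta(t,z)\in\R$, consider
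\begin{equation}\label{eq:ansatz}
v=\varphi b\,dz+y\cdot\alpha+\eta\,\alpha_3,\qquad u=b\,\partial_z+(G_zy)\cdot E+\varphi\eta\,E_3 .
\end{equation}
Then $v=g(u,\cdot)$, and $u$ is divergence-free.

\begin{lemma}\label{lem:reduced}
The field $u$ in (\ref{eq:ansatz}) solves the Euler equations provided that
\begin{align}
(\partial_t+b\,\partial_z)\eta&=0,\label{eq:eta}\\
(\partial_t+b\,\partial_z)y&=\eta\,JG_zy,\label{eq:y}\\
\dot b&=-\frac12\int\big(\langle G_z'y,y\rangle+\varphi'\eta^2\big)\,dz.\label{eq:b}
\end{align}
\end{lemma}

\begin{proof}
We have $dv=dz\wedge(y'\cdot\alpha+\eta'\alpha_3)+\eta\,\alpha_1\wedge\alpha_2$, and therefore
\[i_u\,dv=b\,(y'\cdot\alpha+\eta'\alpha_3)-\big(\langle G_zy,y'\rangle+\varphi\eta\eta'\big)\,dz-\eta\,(JG_zy)\cdot\alpha .\]
By (\ref{eq:eta}) and (\ref{eq:y}), the components of $\partial_tv+i_u\,dv$ along $\alpha_1,\alpha_2,\alpha_3$ vanish. What is left is
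\[\Big(\varphi\dot b+\tfrac12\langle G_z'y,y\rangle+\tfrac12\varphi'\eta^2\Big)\,dz-\tfrac12\,d\big(\langle G_zy,y\rangle+\varphi\eta^2\big).\]
For each $t$ this is the pullback of a 1-form on $S^1$, and its period vanishes by (\ref{eq:b}). So it equals $-dB$ for a smooth function $B(t,z)$.
\end{proof}

\begin{remark}{\rm
It is classical that a transported swirl $\eta$ acts on the remaining directions through a force $-\frac12\eta^2d\varphi$, and this is the basis of \cite{Ta20}. When the base is a circle, only the period of the force survives the pressure. The same averaging occurs in models of convection in a closed loop \cite{We67}.}
\end{remark}

\section{A universal model for systems of oscillators}\label{sec:osc}

We now encode the frequencies $\omega_j$ and the potential $V$ in the function $\eta$.

\begin{proof}[Proof of theorem \ref{thm:osc}]
For a function $\rho$ on $S^1$ put
\[V_\rho(\theta)=\frac12\int\varphi(a+\theta)\rho(a)\,da .\]
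No Fourier coefficient in (\ref{eq:poisson}) vanishes, so every real trigonometric polynomial is of the form $V_\rho$ for a real trigonometric polynomial $\rho$. Adding a constant to $\rho$ adds a constant to $V_\rho$, which does not change (\ref{eq:system}). We may thus assume $\rho>0$. Moreover, for all $m$,
\[\|V_\rho-V_{\tilde\rho}\|_{C^m}\leq\|\varphi\|_{C^m}\|\rho-\tilde\rho\|_{L^1}.\]
By modifying $\sqrt\rho$ on a set of small measure, we find a smooth function $\eta_0$ such that:
\begin{itemize}
\item $\eta_0^2$ is as close to $\rho$ in $L^1$ as we wish;
\item $\eta_0=\omega_j$ on an open arc $I_j$, the arcs $I_1,\dots,I_n$ being disjoint;
\item the first Fourier coefficient of $\eta_0$ is not zero.
\end{itemize}
Up to constants, the potentials $V=V_{\eta_0^2}$ obtained in this way are dense in $C^\infty(S^1)$. We show that (\ref{eq:system}) embeds for each of them.

Choose smooth functions $\chi_j$ supported in $I_j$ with $\int\chi_j^2=\varepsilon\omega_j$. To a point $(\theta,b,\xi)$ we associate the field (\ref{eq:ansatz}) with the same $b$ and with
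\begin{equation}\label{eq:embed}
\eta(z)=\eta_0(a),\qquad y(z)=\sum_{j=1}^n\chi_j(a)R_a\xi_j,\qquad\text{where } a=z-\theta .
\end{equation}
This assignment is smooth. One recovers $b$ from the component along $\partial_z$, and $\theta$ from the first Fourier coefficient of $\eta$. Then
\[\xi_j=\frac1{\varepsilon\omega_j}\int\chi_j(a)R_{-a}\,y(a+\theta)\,da .\]
So the assignment has a smooth left inverse defined near its image, and it is an embedding.

Let $(\theta,b,\xi)(t)$ solve (\ref{eq:system}). Then $(\partial_t+b\,\partial_z)a=0$, which gives (\ref{eq:eta}). Next we use the identities
\[G_z=R_aG_\theta R_{-a},\qquad G_z'=R_aG'_\theta R_{-a},\qquad JR_a=R_aJ .\]
Since $\dot\xi_j=\omega_jJG_\theta\xi_j$ and $\eta_0=\omega_j$ on the support of $\chi_j$, we get
\[(\partial_t+b\,\partial_z)y=\sum_j\chi_j(a)\,\omega_j\,R_aJG_\theta\xi_j=\eta\,JG_zy,\]
which is (\ref{eq:y}). Finally, the $\chi_j$ have disjoint supports, so
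\[\frac12\int\langle G_z'y,y\rangle\,dz=\frac\varepsilon2\sum_j\omega_j\langle G'_\theta\xi_j,\xi_j\rangle=\varepsilon\,\partial_\theta A_\theta(\xi),\qquad \frac12\int\varphi'\eta^2\,dz=V'(\theta).\]
This gives (\ref{eq:b}), and lemma \ref{lem:reduced} applies.
\end{proof}

\section{Return maps and compositions of shears}\label{sec:return}

For the rest of the paper we fix $n$ and positive frequencies $\omega_1,\dots,\omega_n$ which are linearly independent over $\mathbb{Q}$. We write $A=A_0$, so that $A_\theta=A\circ R_{-\theta}$.

We will only use the Euler return maps of the systems in theorem \ref{thm:osc}, on sections
\[\Sigma=\{\theta=0,\ b>0,\ H=E\},\]
in charts $\zeta$ given by $\xi=\xi^*+r\zeta$ with $\xi^*\in\R^{2n}$ and $r>0$. These maps are symplectic. We denote by $\cR$ the class of their limits. It is invariant under changes of chart of this form, and a limit of maps in $\cR$ belongs to $\cR$. We also use repeatedly that a composition of limits is a limit of the corresponding compositions.

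\subsection{The potential as a control}

Let $\lambda>0$ and let $e$ be a smooth positive function on $S^1$. In the region $A_\theta(\xi)<e(\theta)$ consider the equation
\begin{equation}\label{eq:control}
\frac{d\xi}{d\theta}=\lambda\,\big(e(\theta)-A_\theta(\xi)\big)^{-1/2}X_{A_\theta}(\xi).
\end{equation}
Let $P_{\lambda,e}$ be its flow from $\theta=0$ to $\theta=2\pi$, on the open set where this is defined.

\begin{lemma}\label{lem:control}
$P_{\lambda,e}\in\cR$.
\end{lemma}

\begin{proof}
Take $\varepsilon=1/(2\lambda^2)$ and $V=-\varepsilon e$. On the part of the level $H=0$ where $b>0$ we have $b=\lambda^{-1}(e-A_\theta)^{1/2}$. There $\theta$ is increasing, and using it as time turns (\ref{eq:system}) into (\ref{eq:control}). Hence $P_{\lambda,e}$ is the first return map to $\Sigma$. By theorem \ref{thm:osc} it is an Euler return map for a dense set of functions $e$. The general case follows from the continuous dependence of solutions on $e$.
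\end{proof}

Let $K_0=\{\exp(tJG_0)\}$ be the circle in $SL(2,\R)$ which preserves the quadratic form of $G_0$. The group $\G=SL(2,\R)^n$ acts on $\R^{2n}$ factor by factor and contains the torus $\T=K_0^n$. The flow $\exp(tX_A)$ is a one-parameter subgroup of $\T$. By Kronecker's theorem, its part with $t\geq0$ is dense in $\T$.

For constants $e>0$ and $\sigma\geq0$, let $\Phi_{e,\sigma}$ be the time $\sigma$ flow of $(e-A)^{-1/2}X_A$. It is defined on all of $\{A<e\}$, because $A$ is conserved. We call {\it step} either one of the maps $\Phi_{e,\sigma}$ or an element of $\T$. Since $\Phi_{e,t\sqrt e}\to\exp(tX_A)$ as $e\to\infty$, every step is a limit of maps $\Phi_{e,\sigma}$.

\begin{lemma}\label{lem:windows}
If $\Psi_1,\dots,\Psi_L$ are steps and $0\leq\theta_1\leq\dots\leq\theta_L<2\pi$, then
\[(R_{\theta_L}\Psi_LR_{-\theta_L})\circ\dots\circ(R_{\theta_1}\Psi_1R_{-\theta_1})\in\cR .\]
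\end{lemma}

\begin{proof}
Passing to limits, we may assume that $0<\theta_1<\dots<\theta_L<2\pi$ and that $\Psi_l=\Phi_{e_l,\sigma_l}$. For large $\lambda$ choose a smooth function $e$ on $S^1$ such that:
\begin{itemize}
\item $e=e_l$ on the interval $W_l=[\theta_l,\theta_l+\sigma_l/\lambda]$;
\item $e\geq e_l$ on the two intervals of length $\lambda^{-2}$ adjacent to $W_l$;
\item $e=\lambda^4$ on the rest of the circle.
\end{itemize}

We let $\lambda\to\infty$ and examine (\ref{eq:control}) on each piece. On $W_l$ substitute $\theta=\theta_l+s/\lambda$, with $s\in[0,\sigma_l]$. The resulting vector field converges to $(e_l-A_{\theta_l})^{-1/2}X_{A_{\theta_l}}$, with all derivatives, on compact subsets of $\{A_{\theta_l}<e_l\}$. So on these sets the flow across $W_l$ converges to $R_{\theta_l}\Psi_lR_{-\theta_l}$.

On the two adjacent intervals, the right-hand side of (\ref{eq:control}) and each of its $\xi$-derivatives are $O(\lambda)$ on the same compact sets, and they act for a time $\lambda^{-2}$. On the rest of the circle they are $O(\lambda^{-1})$ on any compact set. The flows across all these pieces therefore converge to the identity.

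Thus the given composition is a limit of maps $P_{\lambda,e}$, and lemma \ref{lem:control} applies.
\end{proof}

\subsection{Linear maps}

The angles in lemma \ref{lem:windows} must increase, and they stay within one turn. We now express this restriction as a bound on the linear maps that can be inserted between steps.

The positive definite symmetric $2\times2$ matrices of determinant 1 form a hyperbolic plane. The group $SL(2,\R)$ acts on it isometrically by $\gamma\cdot G=\gamma^{-T}G\gamma^{-1}$, and $K_0$ is the stabilizer of $G_0$. Put $|\gamma|=\mathrm{dist}(G_0,\gamma\cdot G_0)$, and for $\gamma\in\G$ let $|\gamma|$ be the maximum over the $n$ factors. Then
\[|\gamma^{-1}|=|\gamma|,\qquad|\gamma\gamma'|\leq|\gamma|+|\gamma'|,\qquad |k|=0\ \text{ for }k\in\T .\]

\begin{lemma}\label{lem:budget}
There is a constant $c_0>0$ with the following property. If $\Psi_1,\dots,\Psi_L$ are steps and $\gamma_0,\dots,\gamma_L\in\G$ satisfy $\sum|\gamma_l|\leq c_0$, then
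\[F=\gamma_L\Psi_L\,\gamma_{L-1}\cdots\gamma_1\Psi_1\gamma_0\in\cR .\]
\end{lemma}

\begin{proof}
The curve $\delta\mapsto R_\delta\cdot G_0=G_\delta$ runs at constant speed along a circle centred at the identity matrix. It has period $\pi$, and $G_{\pi/2}$ is opposite to $G_0$. Hence $|R_\delta|\leq|R_{\pi/2}|$ for all $\delta$, and there is $C>0$ with $|R_\delta|\geq\delta/C$ for $0\leq\delta\leq\pi/2$.

We claim that every $\gamma\in\G$ with $|\gamma|\leq2|R_\delta|$ can be written as
\begin{equation}\label{eq:cartan}
\gamma=k_3R_{-\delta}\,k_2R_{-\delta}\,k_1,\qquad k_1,k_2,k_3\in\T .
\end{equation}
It suffices to prove this in each factor. As $k$ runs through $K_0$, the point $kR_{-\delta}\cdot G_0$ runs through the circle of radius $|R_\delta|$ centred at $G_0$. This circle contains $R_\delta\cdot G_0$. Therefore
\[|R_{-\delta}kR_{-\delta}|=\mathrm{dist}(R_\delta\cdot G_0,\;kR_{-\delta}\cdot G_0)\]
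takes every value in $[0,2|R_\delta|]$. Two elements of $SL(2,\R)$ with the same value of $|\cdot|$ lie in the same double coset of $K_0$, and the claim follows.

Take $c_0<\pi/(2C)$ and write each $\gamma_l$ as in (\ref{eq:cartan}), with $\delta=C|\gamma_l|$. This expresses $F$ as a composition of steps and of rotations $R_{-\delta}$, $\delta\geq0$, whose angles $\delta$ add up to some $\Theta<\pi$. Write also $R_{-\Theta-\pi}$ as in (\ref{eq:cartan}), with $\delta=\pi/2$. We obtain
\[R_{-\Theta-\pi}\,F=\Psi'_{L'}R_{-\delta_{L'}}\cdots\Psi'_1R_{-\delta_1},\]
where the $\Psi'_l$ are steps, $\delta_l\geq0$ and $\sum\delta_l=\Theta+\pi<2\pi$. With $\theta_l=\delta_1+\dots+\delta_l$, this says that $F$ is the composition of the maps $R_{\theta_l}\Psi'_lR_{-\theta_l}$. Lemma \ref{lem:windows} concludes the proof.
\end{proof}

\subsection{Rescaling}

Let $\ell$ be a linear form on $\R^{2n}$ and let $f$ be a function of one real variable $x$. The vector field $X_\ell$ is constant, and we define the {\it shear}
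\[S(\ell,f)(\zeta)=\zeta+f(\ell(\zeta))\,X_\ell .\]
Since $\ell(X_\ell)=0$, we have
\begin{equation}\label{eq:rules}
S(\ell,f)\,S(\ell,\tilde f)=S(\ell,f+\tilde f),\qquad T^{-1}S(\ell,f)\,T=S(\ell\circ T,f)
\end{equation}
for every $T\in Sp(2n,\R)$. A shear is called {\it basic} if
\[f(x)=t+s\,(e-x)^{-1/2},\qquad t,e\in\R,\quad s\geq0 .\]
It is then defined on $\{\ell<e\}$.

Let $\xi^*\in\R^{2n}$ be the point with all components equal to $(1,0)$, and let $\ell_0\neq0$ be the differential of $A$ at $\xi^*$. The {\it cost} of a composition of basic shears $S(\ell_1,f_1),\dots,S(\ell_L,f_L)$ is the number $\sum_{l=1}^L\|\ell_l-\ell_0\|$.

\begin{proposition}\label{pro:shears}
There is $c_1>0$ such that every composition of basic shears of cost at most $c_1$ belongs to $\cR$.
\end{proposition}

\begin{proof}
For $\gamma\in\G$, the function $A\circ\gamma$ is obtained from $A$ by replacing $G_0$, in the $j$-th summand, by $\gamma_j^TG_0\gamma_j=\gamma_j^{-1}\cdot G_0$. Its differential at $\xi^*$ is given by the first columns of these matrices, multiplied by the $\omega_j$. A positive definite symmetric matrix of determinant 1 is a smooth function of its first column, which can be any vector with positive first entry. So there is $C'>0$ such that every $\ell$ near $\ell_0$ is the differential at $\xi^*$ of some $A\circ\gamma$ with $|\gamma|\leq C'\|\ell-\ell_0\|$.

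Consider a basic shear $S(\ell,f)$ with parameters $t,s,e$, and such a $\gamma$. For small $r>0$ set
\[F_r=\gamma^{-1}\exp(rt\,X_A)\,\Phi_{e_r,\,r^{3/2}s}\,\gamma,\qquad e_r=A(\gamma\xi^*)+re .\]
In the chart $\xi=\xi^*+r\zeta$ we have
\[A(\gamma\xi)=A(\gamma\xi^*)+r\ell(\zeta)+r^2A(\gamma\zeta),\qquad X_{A\circ\gamma}(\xi)=X_\ell+rX_{A\circ\gamma}(\zeta).\]
In this chart $F_r$ is therefore the time $s$ flow of
\[\big(e-\ell-r\,A\circ\gamma\big)^{-1/2}\,\big(X_\ell+rX_{A\circ\gamma}\big),\]
followed by the time $t$ flow of $X_\ell+rX_{A\circ\gamma}$. As $r\to0$ it converges to $S(\ell,f)$, with all derivatives, on compact subsets of $\{\ell<e\}$.

Given a composition of basic shears of cost at most $c_1$, compose the corresponding maps $F_r$, all with the same $r$. The result has the form required in lemma \ref{lem:budget}, and the values of $|\cdot|$ on its linear factors add up to at most $2C'c_1$. For $c_1$ small, it belongs to $\cR$ for every small $r$. Written in the chart $\zeta$ it still belongs to $\cR$, and so does its limit as $r\to0$.
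\end{proof}

\section{Universality for symplectic maps}\label{sec:shears}

In this section we show that the bound on the cost is no restriction. Enlarging a family of motions by conjugations and limits is a standard technique in control theory \cite{JK}.

For $c>0$ let $\cS_c$ be the set of smooth maps $\R^{2n}\to\R^{2n}$ which are limits of compositions of basic shears of cost at most $c$. Each $\cS_c$ is closed under limits, and $\cS_c\circ\cS_{c'}\subset\cS_{c+c'}$. Hence
\[\cS=\bigcap_{c>0}\cS_c\]
is closed under limits and compositions. By proposition \ref{pro:shears}, $\cS\subset\cR$.

\begin{lemma}\label{lem:linear}
$\cS$ contains $Sp(2n,\R)$ and all translations.
\end{lemma}

\begin{proof}
Denote by $T(\ell,\sigma)=S(\ell,\sigma x)$ the transvection $\zeta\mapsto\zeta+\sigma\ell(\zeta)X_\ell$. As $e\to\infty$,
\[2\sigma e^{3/2}\big((e-x)^{-1/2}-e^{-1/2}\big)\longrightarrow\sigma x .\]
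Therefore
\begin{equation}\label{eq:positive}
T(\ell,\sigma)\in\cS_c\qquad\text{if }\sigma>0\text{ and }c\geq\|\ell-\ell_0\| .
\end{equation}

Inverses come from a classical relation. Suppose that $w=\ell(X_{\ell'})\neq0$. Given $\sigma>0$, put $\sigma'=1/(\sigma w^2)$, $T=T(\ell,\sigma)$ and $T'=T(\ell',\sigma')$. Both maps are the identity on $\ker\ell\cap\ker\ell'$. On the complementary plane with basis $X_\ell,X_{\ell'}$, their matrices are
\[\begin{pmatrix}1&\sigma w\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-\sigma'w&1\end{pmatrix}.\]
The product has trace 1, so it has order 6. Thus
\begin{equation}\label{eq:six}
T^{-1}=T'(TT')^5 .
\end{equation}

Now let $\mu$ be a linear form with $\mu(X_{\ell_0})\neq0$, and put $\ell_\delta=\ell_0+\delta\mu$ for $\delta>0$. Apply (\ref{eq:six}) with $\ell=\ell_0$ and $\ell'=\ell_\delta$. By (\ref{eq:positive}), $T(\ell_0,-\sigma)\in\cS_c$ for all $c>6\delta\|\mu\|$. As $\delta$ is arbitrary, $T(\ell_0,\sigma)\in\cS$ for all real $\sigma$.

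Take $T_\delta=T(\ell_0,-1/\ell_\delta(X_{\ell_0}))$. Both $T_\delta$ and its inverse lie in $\cS$, and $\ell_\delta\circ T_\delta=\ell_\delta-\ell_0=\delta\mu$. By (\ref{eq:rules}), for $\sigma>0$,
\[T(\mu,\sigma)=T(\delta\mu,\sigma/\delta^2)=T_\delta^{-1}\;T(\ell_\delta,\sigma/\delta^2)\;T_\delta .\]
The right-hand side lies in $\cS_c$ for all $c>\delta\|\mu\|$, and the left-hand side does not depend on $\delta$. So $T(\mu,\sigma)\in\cS$. Passing to limits, this holds for every $\mu$, and by (\ref{eq:six}) it also holds for $\sigma<0$. Transvections generate $Sp(2n,\R)$, which is thus contained in $\cS$.

The basic shears along $\ell_0$ with $s=0$ and $e\to\infty$ give the translations along $X_{\ell_0}$. Their conjugates by $Sp(2n,\R)$ give all translations.
\end{proof}

\begin{lemma}\label{lem:poly}
$\cS$ contains $S(\ell,f)$ for every linear form $\ell$ and every polynomial $f$.
\end{lemma}

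\begin{proof}
The group $Sp(2n,\R)$ is transitive on non-zero linear forms. By (\ref{eq:rules}) and lemma \ref{lem:linear}, the set
\[\mathcal P=\{f\in\R[x]\;:\;S(\ell,\sigma f)\in\cS\text{ for all }\sigma\in\R\}\]
does not depend on $\ell\neq0$. It is a vector space which contains $1$ and $x$. Conjugation by translations shows that it is invariant under $f(x)\mapsto f(x+t)$. So if $\mathcal P$ contains a polynomial of degree $d$, it contains all polynomials of degree at most $d$.

For $\sigma>0$ and $e\to\infty$ we have
\[\tfrac83\sigma e^{5/2}\big((e-x)^{-1/2}-e^{-1/2}-\tfrac12e^{-3/2}x\big)\longrightarrow\sigma x^2 .\]
The shear along $\ell_0$ defined by the left-hand side is the composition of a basic shear of cost zero and a transvection. Hence $S(\ell_0,\sigma x^2)\in\cS$. Its conjugate by $-\mathrm{Id}$ is $S(\ell_0,-\sigma x^2)$, and we conclude that $x^2\in\mathcal P$.

Suppose that $x^{d-1}\in\mathcal P$ with $d\geq3$. Then $\cS$ contains the Hamiltonian flow of every real multiple of $p_1^d$. It also contains the quadratic shear $p_1\mapsto p_1+sq_1^2$ and its inverse. By conjugation, for all $s\neq0$ and all real $\sigma$, it contains the flow of
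\[\sigma s^{-d}(p_1+sq_1^2)^d=\sigma\,(q_1^2+p_1/s)^d .\]
Letting $s\to\infty$ we obtain the flow of $\sigma q_1^{2d}$, that is, $x^{2d-1}\in\mathcal P$. So $\mathcal P$ contains polynomials of arbitrarily large degree.
\end{proof}

The remaining step, the approximation of symplectic maps by compositions of polynomial shears, is known \cite{Fo96,Tu03}. We include the short argument.

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $f$ be a symplectic embedding of an open ball, which we may assume to be centred at $0$. Let $K$ be a smaller concentric closed ball. The maps
\[f_t(\zeta)=t^{-1}\big(f(t\zeta)-f(0)\big)+tf(0),\qquad 0<t\leq1,\]
extend smoothly to $t=0$ and join $df(0)$ to $f$ through symplectic embeddings. Since $Sp(2n,\R)$ is connected, $f$ is isotopic to the inclusion through symplectic embeddings. The ball is simply connected, so this isotopy is generated by a time-dependent Hamiltonian, which we cut off away from the image of $K$. Near $K$, the map $f$ is then the time one map of a compactly supported Hamiltonian $h_t$.

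Approximate $h_t$ by a Hamiltonian which is piecewise constant in $t$ and, on a large ball, approximate each piece by a polynomial. Every polynomial on $\R^{2n}$ is a finite sum of multiples of powers of linear forms, and the flow of each summand consists of polynomial shears. By the Lie--Trotter formula, which holds with all derivatives on compact sets, $f$ is a limit of compositions of polynomial shears.

By lemma \ref{lem:poly} these compositions lie in $\cS\subset\cR$, and therefore $f\in\cR$. The last assertions of the theorem follow from the definition of $\cR$ and the properness of $H$.
\end{proof}

\begin{remark}{\rm
We have used only two properties of the metric. The positive function $\varphi$, of mean 1, has no vanishing Fourier coefficient. The positive definite matrix $G_0$, of determinant 1, is not the identity. Hence the theorems also hold for real analytic metrics arbitrarily $C^\infty$-close to the locally homogeneous metric $dz^2+\alpha_1^2+\alpha_2^2+\alpha_3^2$.}
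\end{remark}

\begin{remark}{\rm
If $u(t)$ is a solution, so is $\kappa u(\kappa t)$ for every $\kappa>0$, and this rescaling does not change return maps. The energy levels of (\ref{eq:system}) are compact. So the dynamics in theorem \ref{thm:main} occur at any prescribed positive energy. They also occur in any $C^\infty$-neighbourhood of the fluid at rest.}
\end{remark}

\section{Universality for hyperbolic sets}\label{sec:hyp}

To pass from symplectic maps to arbitrary ones we use the cotangent lift, which preserves the Liouville form and restricts to the given map on the zero section.

\begin{proof}[Proof of corollary \ref{cor}]
Embed $Q$ in some $\R^L$, and extend $f$ and $f^{-1}$ to smooth maps $f_+,f_-\colon\R^L\to\R^L$. The map
\[(x,y)\longmapsto\big(y+f_+(x),\;x-f_-(y+f_+(x))\big)\]
is a composition of invertible maps, so it is a diffeomorphism of $\R^n$, where $n=2L$. It restricts to $f$ on $Q=Q\times\{0\}$.

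Take a compactly supported vector field on $\R^n$ which, on a tubular neighbourhood of $Q$, is minus the radial field of the normal bundle. Compose the diffeomorphism above with the flow of this field for a long time. We obtain a diffeomorphism $\tilde f$ of $\R^n$ which still extends $f$, and which contracts the normal bundle of $Q$ more strongly than $df$ contracts any vector tangent to $Q$. Then $TQ$ has a continuous $d\tilde f$-invariant complement, which is uniformly contracted. In particular, every hyperbolic set of $f$ is hyperbolic for $\tilde f$.

Let $F$ be the cotangent lift of $\tilde f$ to $T^*\R^n=\R^{2n}$, and let $j$ be the inclusion of $Q$ in the zero section. Then $F$ is symplectic and $F\circ j=j\circ f$. Theorem \ref{thm:main}, applied to $F$ on a ball containing $j(Q)$, gives the first assertion.

Along the zero section, $dF$ is the direct sum of $d\tilde f$ and its inverse transpose. Hence $j(\Lambda)$ is a hyperbolic set of $F$. By the structural stability of hyperbolic sets \cite[Theorem 18.2.1]{KH}, every map which is $C^1$-close enough to $F$ near $j(\Lambda)$ has a compact hyperbolic set on which it is topologically conjugate to $F|_{j(\Lambda)}$. Theorem \ref{thm:main} provides Euler return maps with this property.
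\end{proof}

\section{Conclusions and future work}

The Euler equations of the $4$-manifold $(M,g)$ realize, as return maps, a $C^\infty$-dense set of symplectic maps in every dimension. They also realize all hyperbolic sets of diffeomorphisms, up to topological conjugacy. The metric is fixed once and for all, and the dynamics are selected by the initial condition alone.

Our statements concern return maps, and for non-conservative maps they are weaker in one respect than the theorem of \cite{To22}. In the first part of corollary \ref{cor}, the submanifold $j(Q)$ is only approximately invariant. We do not know whether a single Riemannian manifold contains a dense set of non-conservative flows on exactly invariant submanifolds. Nor do we know whether every smooth flow embeds without perturbation, even if the manifold may depend on the flow. We make no claim about the stability of our invariant manifolds in the full phase space.

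The construction uses one dimension for the circle along which the pressure averages, and three for the Heisenberg fibre which makes the fluid oscillate. The main remaining question is whether a universal model exists in dimension three.

\end{document}
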